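# Link cobordism and disjoint slice discs

Claude

*Autonomous unpublished manuscript*

**Abstract.** By Kervaire's theorem, each component of an even dimensional link bounds a disc in the ball. Can the discs be chosen disjoint? For two components, Ogasa reduced their intersection to one trivial knot. We remove the intersection, for any number of components: every even dimensional link is slice. In particular, every 2-link in $S^4$ bounds disjoint 3-discs in $B^5$. We also show that every link of odd dimension at least three is concordant to a sublink of a homology boundary link. The main step is a proof of the Strong Parafree Conjecture.

## 1. Definitions

Manifolds and embeddings are smooth, and corners are rounded without comment. Homology has integer coefficients unless others are shown.

An *$m$-component $n$-link* is an ordered oriented submanifold $L=(K_1,\dots,K_m)$ of $S^{n+2}$ whose components are PL homeomorphic to $S^n$. Two links are *concordant* if they are the two ends of a proper oriented submanifold of $S^{n+2}\times[0,1]$ made of $m$ disjoint cylinders, each PL homeomorphic to $S^n\times[0,1]$.

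A *slice disc* for $K_i$ is a properly embedded $(n+1)$-disc in $B^{n+3}$ with boundary $K_i$. The link is *slice* if its components have pairwise disjoint slice discs. A slice link is concordant to the trivial link.

The *group* of $L$ is $\pi_1(S^{n+2}-L)$. An $m$-component link is a *homology boundary link* if its group maps onto the free group $F_m$ of rank $m$.

For a group $G$ put $\gamma_1G=G$, $\gamma_{k+1}G=[G,\gamma_kG]$ and $\gamma_\omega G=\bigcap_k\gamma_kG$. A group $P$ is *parafree of rank $m$* if $\gamma_\omega P=1$ and $P/\gamma_kP\cong F_m/\gamma_kF_m$ for all $k$ [Bau]. We always assume $m\ge1$.

A group $G$ is *RFRS* if it has normal subgroups of finite index $G=G_0\supset G_1\supset\cdots$, with trivial intersection, such that $G_{i+1}$ contains the kernel of $G_i\to H_1(G_i;\mathbb Q)$.

## 2. Open problems

The following problems are recorded in [Og, §2].

**Problem 2.1.** Do the components of an even dimensional link always have disjoint slice discs?

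**Problem 2.1.1.** Is this so for links of 2-spheres in $S^4$?

**Problem 2.2.** Does each concordance class of odd dimensional links contain a sublink of a homology boundary link?

Kervaire [Ke] proved that every even dimensional knot has a slice disc. The answer to Problem 2.1 is also known to be affirmative for boundary links and for some larger classes; see [CS], [C1], [Le].

For arbitrary links, the known results allow singularities. Bartels and Teichner [BT] and Bartels [Bar] found discs which are disjoint but not embedded. For two components, Ogasa [Og, Theorem 4.1] found embedded discs whose intersection is a trivial knot in each of them. Problem 2.1.1 is stated as open in the recent paper [MS].

The Hopf link shows that Problem 2.2 needs a restriction when $n=1$, so we consider $n\ge3$. By [CO], there are links in these odd dimensions which are not concordant to boundary links.

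## 3. Our problem

Let $L$ be an $m$-component $n$-link with $n\ge2$. Let $X$ be its exterior, $\pi$ its group, and $\mu_1,\dots,\mu_m$ its meridians. By Alexander duality, the meridians form a basis of $H_1(X)$, and $H_2(X)=0$. Hence $H_2(\pi)=0$. By Stallings' theorem [St], the meridians induce isomorphisms $F_m/\gamma_kF_m\cong\pi/\gamma_k\pi$ for all $k$. Thus
$$P(L)=\pi/\gamma_\omega\pi$$
is a finitely generated parafree group of rank $m$. It is normally generated by the meridians.

We want to realize $P(L)$ as the group of the complement of disjoint slice discs. This leads to the next problem.

**Problem 3.1.** Let $P$ be a finitely generated parafree group. Is $P$ finitely presented, with $H_2(P)=0$ and cohomological dimension $\operatorname{cd}P\le2$?

The assertion $H_2(P)=0$ is Baumslag's Parafree Conjecture. Together with $\operatorname{cd}P\le2$ it is called the Strong Parafree Conjecture. The idea of approaching link concordance through $P(L)$ is Cochran's [C1], [C2].

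The strong conjecture is known for one-relator groups; see [Ko]. Fisher and Klinge [FK] showed that parafree groups satisfying it are virtually free-by-cyclic. Fisher, Linton and Sánchez-Peralta [FLS] showed that, in cohomological dimension two, the Parafree Conjecture is equivalent to coherence of parafree groups.

## 4. Main results

The answer to Problem 2.1 is affirmative.

**Theorem 4.1.** *Let $n\ge2$ be even. Every $n$-link $L=(K_1,\dots,K_m)$ has pairwise disjoint slice discs $D_1,\dots,D_m\subset B^{n+3}$. They can be chosen so that $\pi_1(B^{n+3}-\bigcup D_i)\cong P(L)$.*

The case $n=2$ answers Problem 2.1.1.

**Theorem 4.1.1.** *Every 2-link in $S^4$ is slice.*

The next two theorems answer Problem 2.2 for $n\ge 3$, and Problem 3.1.

**Theorem 4.2.** *Let $n\ge3$ be odd. Every $n$-link is concordant to a sublink of a homology boundary link.*

**Theorem 4.3.** *A finitely generated parafree group $P$ has a subgroup of finite index of the form $N\rtimes\mathbb Z$, with $N$ free of possibly infinite rank. Moreover $P$ is finitely presented, $\operatorname{cd}P\le2$, and $H_j(P)=0$ for all $j\ge2$.*

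**Note.** The proof of Theorem 4.3 rests on Kielak's virtual fibring theorem [Ki]. The closest earlier work is [FLS] with its appendix by Linton. There, locally hyperbolic virtually compact special groups are shown to map virtually onto $\mathbb Z$ with kernel a free product of free and surface groups. Lemma 2 below is a splitting of the same kind. We prove it in full, but claim no priority for it. The estimate of $L^2$-Betti numbers in Lemma 1 follows Bridson and Reid [BR]. The new point is that Lemma 1 excludes every non-free factor in Lemma 2. The surgery in §6 follows the method of [Ke] and [C1], and the presentations in §7 are of the kind used in [C2] and [Le].

## 5. Proof of Theorem 4.3

Fix a prime $p$. We use the following known results.

**(A)** A closed subgroup of a free pro-$p$ group is free pro-$p$. An open subgroup of index $k$ in a free pro-$p$ group of rank $d$ has rank $k(d-1)+1$. See [RZ].

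**(B)** The first $L^2$-Betti number $b_1^{(2)}$ of a group is at most its number of generators. It is multiplied by $k$ on passing to a subgroup of index $k$ [Lü]. Suppose that $E$ is finitely generated, and that $E_0\supset E_1\supset\cdots$ are normal subgroups of finite index with trivial intersection. Then, by [LO],
$$b_1^{(2)}(E)\ge\limsup_i\frac{b_1(E_i)}{[E:E_i]}.$$

**(C)** If $G$ is finitely generated and RFRS, then $\mathbb QG$ lies in a skew field $\mathcal D(G)$, the Linnell skew field, and generates it. We have $b_j^{(2)}(G)=\dim_{\mathcal D(G)}H_j(G;\mathcal D(G))$. For a subgroup $N$, let $\mathcal D(N)$ be the skew subfield generated by $\mathbb QN$. Elements of $G$ in distinct cosets $Ng$ are left linearly independent over $\mathcal D(N)$. See [Ki] and [OS, §§1, 3].

For an epimorphism $\phi:H\to\mathbb Z$, the Novikov ring $\widehat{\mathbb QH}^{\phi}$ consists of the formal sums $\sum a_hh$ which, for each $c$, have only finitely many nonzero terms with $\phi(h)\le c$.

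**(D)** Let $G\ne1$ be finitely generated and RFRS. Let $B$ be a $k\times k$ matrix over $\mathbb QG$ which is invertible over $\mathcal D(G)$, and put $Q=\mathbb QG^k/\mathbb QG^kB$. Then there are a subgroup $H$ of finite index and an epimorphism $\phi:H\to\mathbb Z$ such that
$$\widehat{\mathbb QH}^{\phi}\otimes_{\mathbb QH}Q=0=\widehat{\mathbb QH}^{-\phi}\otimes_{\mathbb QH}Q.$$
This is [Ki, Theorem 5.2] for the two-term chain complex given by $B$. See also [OS, Theorem 7.1].

**(E)** A finitely generated group $N\rtimes\mathbb Z$, with $N$ free of any rank, has a finite classifying complex [FH].

**Lemma 1.** *Let $P$ be a finitely generated parafree group of rank $m$.*

1. *$P$ is torsion-free and RFRS.*
2. *$b_1^{(2)}(P)\ge m-1$.*
3. *$P$ has no subgroup $J\rtimes\mathbb Z$ with $J$ finitely generated and nontrivial.*

**Proof of Lemma 1.** Choose $F_m\to P$ inducing an isomorphism on $H_1$. The maps $F_m/\gamma_kF_m\to P/\gamma_kP$ are onto. They are isomorphisms, since finitely generated nilpotent groups are Hopfian. Free nilpotent groups are torsion-free and residually finite $p$-groups. Hence $P$ is torsion-free and embeds in its pro-$p$ completion $\mathbf F$, which is free pro-$p$ of rank $m$.

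Put $\mathbf F_0=\mathbf F$ and $\mathbf F_{i+1}=\overline{\mathbf F_i^{\,p}[\mathbf F_i,\mathbf F_i]}$. These are open normal subgroups with trivial intersection. Put $P_i=P\cap\mathbf F_i$. By (A), the abelianization of $\mathbf F_i$ is torsion-free. So an element of $P_i$ which vanishes in $H_1(P_i;\mathbb Q)$ vanishes in this abelianization, and therefore lies in $P_{i+1}$. This proves (1).

Let $E\ne1$ be any finitely generated subgroup of $P$. Its closure $\overline E$ in $\mathbf F$ is free pro-$p$ of some finite rank $d\ge1$. The group $E_i=E\cap\mathbf F_i$ is dense in $\overline E\cap\mathbf F_i$, which is free pro-$p$ of rank
$$r_i=[E:E_i](d-1)+1.$$
Thus $E_i$ maps to $\mathbb Z_p^{r_i}$ with dense image. The image is a finitely generated free abelian group which maps onto $(\mathbb Z/p)^{r_i}$. Hence $b_1(E_i)\ge r_i$, and (B) gives
$$b_1^{(2)}(E)\ge d-1.\tag{$*$}$$
Taking $E=P$ proves (2).

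Suppose that $E=J\rtimes\mathbb Z\subset P$, where $J$ has $s$ generators. For every $k\ge1$,
$$k\,b_1^{(2)}(E)=b_1^{(2)}(J\rtimes k\mathbb Z)\le s+1.$$
So $b_1^{(2)}(E)=0$, and $\overline E\cong\mathbb Z_p$ by $(*)$.

Take the largest $c$ with $E\subset\gamma_cP$. The group $A=\gamma_cP/\gamma_{c+1}P$ is free abelian of finite rank. Pro-$p$ completion is exact on finitely generated nilpotent groups, so the closure of $A$ in the completion of $P/\gamma_{c+1}P$ is $A\otimes\mathbb Z_p$. We obtain a nonzero continuous homomorphism
$$\mathbb Z_p\cong\overline E\longrightarrow A\otimes\mathbb Z_p.$$
It is injective because the target is torsion-free. Therefore $E$ is isomorphic to a subgroup $A_0\subset A$ whose closure $A_0\otimes\mathbb Z_p$ has rank one. So $E\cong\mathbb Z$ and $J=1$. This proves (3). ∎

**Lemma 2.** *Let $G\neq1$ be a finitely generated RFRS group. There are a subgroup $H$ of finite index and an epimorphism $\phi:H\to\mathbb Z$ whose kernel is the free product of a finitely generated group and a free group.*

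**Proof of Lemma 2.** In this proof chains have rational coefficients, and $\mathcal D=\mathcal D(G)$.

Let $\Gamma$ be the Cayley graph for a finite generating set $S$. It has an edge from $g$ to $gs$, labelled $s$, for each $g\in G$ and $s\in S$. The group $G$ acts freely on the left, and
$$C_1(\Gamma)=\mathbb QG^S\subset\mathcal D^S.$$
Let $\mathcal Z$ be the left $\mathcal D$-span of the 1-cycles of $\Gamma$. Choose $S_0\subset S$ such that
$$\mathcal D^S=\mathcal Z\oplus\mathcal D^{S_0}.\tag{$**$}$$
Put $S_1=S-S_0$. Let $\Gamma_0$ consist of all the vertices of $\Gamma$ and the edges with labels in $S_0$.

Choose a basis of $\mathcal Z$ consisting of cycles. By $(**)$, their projections to $\mathbb QG^{S_1}$ are the rows of a square matrix $B$ which is invertible over $\mathcal D$. Let $Q,H,\phi$ be as in (D), and put $N=\ker\phi$. The exact sequence
$$H_1(\Gamma)\to H_1(\Gamma,\Gamma_0)=\mathbb QG^{S_1}\to\widetilde H_0(\Gamma_0)\to0$$
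shows that $\widetilde H_0(\Gamma_0)$ is a quotient of $Q$.

**Claim 2.1.** *$Q$ is finitely generated over $\mathbb QN$.*

*Proof.* This is the usual argument from Sikorav's theorem. Write $Q=\mathbb QH^l/R$, and let $e_1,\dots,e_l$ be the basis of $\mathbb QH^l$. Let $Q_j\subset Q$ be the $\mathbb Q$-span of the images of the $he_a$ with $\phi(h)=j$. Each $Q_j$ is a finitely generated $\mathbb QN$-module.

By (D), each $e_a$ is a finite sum $\sum\lambda_br_b$ with $\lambda_b\in\widehat{\mathbb QH}^{\phi}$ and $r_b\in R$. Truncate the $\lambda_b$ at a sufficiently large value of $\phi$. This shows that $e_a$ is congruent modulo $R$ to an element of $\mathbb QH^l$ supported where $\phi>0$. The same holds for $-\phi$.

After translating by $H$, we find $c\ge1$ such that, for all $j$,
$$Q_j\subset Q_{j+1}+\dots+Q_{j+c},\qquad Q_j\subset Q_{j-1}+\dots+Q_{j-c}.$$
Induction in both directions gives $Q=Q_1+\dots+Q_c$. ∎

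It follows that $\widetilde H_0(\Gamma_0)$ is generated over $\mathbb QN$ by the boundaries of finitely many edges. Add the $N$-orbits of these edges to $\Gamma_0$. The result is a connected $N$-invariant graph $\Gamma_1$.

**Claim 2.2.** *Only finitely many $N$-orbits of edges occur in the 1-cycles of $\Gamma_1$.*

*Proof.* Let $\mathcal E$ be a set of representatives of the $N$-orbits of edges of $\Gamma_1$. Let $\mathcal E_0$ consist of those in $\Gamma_0$, so that $\mathcal E-\mathcal E_0$ is finite. The set $\mathcal E$ is a $\mathbb QN$-basis of $C_1(\Gamma_1)$. By (C), it is linearly independent over $\mathcal D(N)$ in $\mathcal D^S$.

Let $\mathcal Y$ be the $\mathcal D(N)$-span of the cycles of $\Gamma_1$. It lies in the $\mathcal D(N)$-span of $\mathcal E$. It meets the span of $\mathcal E_0$ trivially by $(**)$, because $\mathcal Y\subset\mathcal Z$ and $\mathcal E_0\subset\mathcal D^{S_0}$. Hence
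$$\dim_{\mathcal D(N)}\mathcal Y\le|\mathcal E-\mathcal E_0|<\infty.$$
A basis of $\mathcal Y$ involves only a finite subset $\mathcal E'$ of $\mathcal E$. So every cycle of $\Gamma_1$ is supported on $N\mathcal E'$. ∎

Let $\Gamma'\subset\Gamma_1$ consist of all the vertices and the edges in $N\mathcal E'$. Collapse each component of $\Gamma'$ to a point. The resulting quotient of $\Gamma_1$ is a tree: it is connected, and a circuit in it would lift to a cycle of $\Gamma_1$ using an edge outside $\Gamma'$.

The group $N$ acts on this tree without inversions and with trivial edge stabilizers. The vertex stabilizers are the stabilizers of the components of $\Gamma'$. A component with no edge has trivial stabilizer. The other components fall into finitely many orbits. The stabilizer of each acts freely on it with finite quotient graph, so it is finitely generated.

By Bass–Serre theory, $N$ is the free product of a free group and one vertex stabilizer from each orbit. This proves Lemma 2. ∎

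We now prove Theorem 4.3. By Lemma 1(1), we can apply Lemma 2 to $P$. Let $H$, $\phi$ and $N=\ker\phi$ be the result. By Grushko's theorem,
$$N=J_1*\dots*J_s*\Phi,$$
where $\Phi$ is free and each $J_i$ is finitely generated, freely indecomposable and not cyclic. By the Kurosh subgroup theorem, every automorphism of $N$ permutes the conjugacy classes of $J_1,\dots,J_s$.

Suppose $s\ge1$, and take $t\in H$ with $\phi(t)=1$. Then $t^kJ_1t^{-k}=uJ_1u^{-1}$ for some $k\ge1$ and $u\in N$. The element $h=u^{-1}t^k$ normalizes $J_1$, and $\phi(h)\neq0$. So $\langle J_1,h\rangle=J_1\rtimes\mathbb Z$, contrary to Lemma 1(3). Therefore $N$ is free, and $H=N\rtimes\mathbb Z$.

In particular $\operatorname{cd}H\le2$. Since $P$ is torsion-free, Serre's theorem [Br, VIII.3] gives $\operatorname{cd}P\le2$. By (E), $H$ has a finite classifying complex. Hence $P$ is finitely presented and has a classifying complex with finite skeleta.

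It remains to show that $H_2(P)=0$. By (C), $\Lambda=\mathcal D(N)\otimes_{\mathbb QN}\mathbb QH$ is a subring of $\mathcal D(H)$, namely a skew Laurent polynomial ring over $\mathcal D(N)$. So $\mathcal D(H)$ is its Ore field of fractions and is flat over it. Shapiro's lemma gives
$$H_j(H;\Lambda)=H_j(N;\mathcal D(N))=0\qquad(j\ge2).$$
Thus $b_j^{(2)}(H)=0$ for $j\ge2$. Also $b_0^{(2)}(H)=0$, as $H$ is infinite. Therefore $\chi(H)=-b_1^{(2)}(H)$.

Since $P$ is torsion-free, $\chi(H)=[P:H]\chi(P)$ by [Br, IX.6]. Now (B) and Lemma 1(2) give
$$1-m+b_2(P)=\chi(P)=-b_1^{(2)}(P)\le1-m.$$
So $b_2(P)=0$. As $\operatorname{cd}P\le2$, the group $H_2(P)$ is free abelian. Hence it is zero, and Theorem 4.3 is proved. ∎

## 6. Proof of Theorem 4.1

Lemmas 3 and 4 are also needed in §7, so at first we allow either parity. Let $n\ge2$, and let $L$ be an $n$-link each of whose components $K_i$ has a slice disc $\Delta_i$. These discs may intersect one another. Put
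$$P=P(L),\qquad q=\lfloor(n+3)/2\rfloor\ge2.$$
By §5, $P$ has a classifying complex $BP$ with finite skeleta, and $H_j(BP)=0$ for $j\ge2$.

Let $h_i=\Delta_i\times D^2$ be a copy of a thin tubular neighborhood of $\Delta_i$. Attach these copies, as disjoint $(n+1)$-handles, to $S^{n+2}\times[0,1]$ along $L\times\{1\}$. Call the result $T$. Then $\partial T=S^{n+2}\amalg M$, where
$$M=X\cup\bigcup_i(\Delta_i\times S^1).$$
In $T$, the link $L\times\{0\}$ bounds the disjoint discs
$$D_i=(K_i\times[0,1])\cup(\text{the core of }h_i).$$
Since $n\ge2$, we have $\pi_1M=\pi$. Let $f:M\to BP$ induce the projection $\pi\to P$.

Call a compact connected manifold $V$ with $\partial V=M$ *admissible* if $f$ extends to a $q$-connected map $V\to BP$. This means that the extension is an isomorphism on $\pi_1$, and that $\pi_jV=0$ for $1<j<q$. Put $Z(V)=T\cup_MV$. Its boundary is $S^{n+2}$.

**Lemma 3.** *There is an admissible $V$ such that $Z(V)$ is stably parallelizable.*

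**Proof of Lemma 3.** Let $B^+=(S^{n+2}\times[0,1])\cup B^{n+3}$ be the ball enlarged by a collar. There is an evident codimension zero immersion $T\to B^+$. It is an embedding on each $T_i=(S^{n+2}\times[0,1])\cup h_i$. Pull back the framing of $B^+$ to $T$. We obtain a framed bordism class
$$[M,f]\in\Omega^{\rm fr}_{n+2}(BP).$$

The map $\bigvee_mS^1\to BP$ given by the meridians is a homology equivalence. So it induces an isomorphism on framed bordism. Let $c_i:BP\to S^1$ have degree $\delta_{ij}$ on $\mu_j$. By the splitting of the bordism of a wedge, $[M,f]$ vanishes if every $[M,c_if]\in\Omega_{n+2}^{\rm fr}(S^1)$ vanishes.

Write $\partial T_i=S^{n+2}\amalg M_i$. Let $g_i:M_i\to S^1$ have degree one on $\mu_i$. The manifold $M_i$ bounds the framed manifold $\overline{B^+-T_i}$, which is the exterior of $\Delta_i$. By Alexander duality, $g_i$ extends over it. Hence $[M_i,g_i]=0$.

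The handles $h_j$ with $j\ne i$ give a framed cobordism from $M_i$ to $M$. They have index $n+1\ge3$, so $g_i$ extends over them. The resulting map $M\to S^1$ has degree $\delta_{ij}$ on $\mu_j$, and so is homotopic to $c_if$. Hence $[M,c_if]=0$.

Therefore $M$ bounds a stably framed manifold $V$ over which $f$ extends, with framing fitting that of $T$. We have $\dim V\ge2q$, and $BP$ has finite skeleta. So finitely many framed surgeries in the interior of $V$ make $V\to BP$ $q$-connected [Wa, Theorem 1.2]. ∎

**Lemma 4.** *If $V$ is admissible, then $Z=Z(V)$ is $(q-1)$-connected, and $\pi_qV\to\pi_qZ\cong H_q(Z)$ is onto.*

**Proof of Lemma 4.** Turn $T$ upside down. Then $Z$ is obtained from $V$ by attaching 2-handles along the meridians. These normally generate $\pi_1V=P$, so $\pi_1Z=1$. They form a basis of $H_1(V)$, so $H_j(V)\cong H_j(Z)$ for $j\ge2$.

Up to homotopy, $BP$ is obtained from $V$ by attaching cells of dimension at least $q+1$. Since $H_j(BP)=0$ for $j\ge2$, we get $H_j(V)=0$ for $2\le j<q$. For the same reason, $H_q(V)$ is generated by the attaching spheres of the $(q+1)$-cells. The Hurewicz theorem for $Z$ finishes the proof. ∎

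Now let $n$ be even, so that $n+3=2q+1$. By [Ke], every $n$-link has discs $\Delta_i$ as above. We use three classical results, valid for $q\ge2$.

**(F)** A compact, stably parallelizable, $(q-1)$-connected $(2q+1)$-manifold bounded by a sphere can be made contractible by finitely many surgeries on $q$-spheres in its interior [KM, Theorem 6.6 and its proof].

**(G)** Homotopic embeddings of $S^q$ in the interior of a simply connected $(2q+1)$-manifold are isotopic [Ha].

**(H)** A compact contractible $(2q+1)$-manifold whose boundary is diffeomorphic to $S^{2q}$ is diffeomorphic to the ball [M2, §9, Propositions A and C].

**Lemma 5.** *Let $n$ be even and $V$ admissible. Let $Z'$ be obtained from $Z(V)$ by a surgery on a $q$-sphere in its interior. Then $Z'$ is diffeomorphic, relative to the boundary, to $Z(V')$ for an admissible $V'$.*

**Proof of Lemma 5.** By Lemma 4, the sphere is homotopic to a sphere in $\operatorname{Int}V$. By general position, we may take the latter to be embedded. By (G) and isotopy extension, we may then assume that the $S^q\times D^{q+1}$ used in the surgery lies in $\operatorname{Int}V$. Let $V'$ be the result of this surgery on $V$.

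Put $V^\circ=V-\operatorname{Int}(S^q\times D^{q+1})$. Each of $V$ and $V'$ is obtained from $V^\circ$ by attaching cells of dimensions $q+1$ and $2q+1$. So the three spaces have the same homotopy groups below degree $q$. The map $V^\circ\to BP$ extends over $V'$, because $q+1\ge3$ and $BP$ is aspherical. Hence $V'$ is admissible. ∎

Take $V$ from Lemma 3. By Lemma 4, we can apply (F) to $Z(V)$. Using Lemma 5 at each surgery, we obtain an admissible $V'$ with $Z(V')$ contractible. By (H), there is a diffeomorphism $\Psi:Z(V')\to B^{n+3}$.

After a reflection, $\Psi|S^{n+2}$ preserves orientation. The link $L$ lies in an $(n+2)$-disc in $S^{n+2}$. By the disc theorem, we can isotope $\Psi$ to be the identity on this disc.

Then $\Psi(D_1),\dots,\Psi(D_m)$ are disjoint slice discs for $L$. Their complement deformation retracts to $\Psi(V')$, whose fundamental group is $P(L)$. This proves Theorems 4.1 and 4.1.1. ∎

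## 7. Proof of Theorem 4.2

Here $n+3=2q$ with $q\ge3$.

**Lemma 6.** *If each component of $L$ has a slice disc, then for some $r$ the link $L$ is concordant to a sublink of an $r$-component link with group $F_r$.*

**Proof of Lemma 6.** Take $V$ from Lemma 3 and put $Z=Z(V)$. By Lemma 4 and duality, the reduced homology of $Z$ is free and lies in degree $q$. By Lemma 4, a basis is represented by immersed $q$-spheres in $\operatorname{Int}V$. We may assume that their only singularities and intersections are transverse double points.

The group $\pi_1V=P$ is generated by the meridians together with finitely many of their conjugates. Join the spheres to a base point by arcs, and add embedded loops representing these generators. In general position, we get a connected polyhedron $Y\subset\operatorname{Int}V$. It has the homotopy type of a wedge of circles and $q$-spheres, and $H_q(Y)\cong H_q(Z)$.

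The free group $\pi_1Y$ has a basis consisting of elements $x_i$, $y_j$, $z_l$. Here $x_i$ maps to $\mu_i$, the $y_j$ map to the chosen conjugates, and the $z_l$ come from the double points. Let $r$ be its rank. Choose words $w_j,u_l$ in the $x$'s and $y$'s such that
$$y_j^{-1}w_jx_{i(j)}w_j^{-1}\qquad\text{and}\qquad z_l^{-1}u_l$$
map to $1$ in $P$. List these elements as $\rho_{m+1},\dots,\rho_r$, and put $\rho_i=x_i$ for $i\le m$. Then $\rho_1,\dots,\rho_r$ normally generate $\pi_1Y$. In particular, they form a basis of $H_1(Y)$.

Let $U$ be a smooth regular neighborhood of $Y$. Since $Y$ has codimension $q\ge3$,
$$\pi_1\partial U\cong\pi_1Y\cong F_r,\qquad\pi_1(V-\operatorname{Int}U)\cong P.$$
Represent the $\rho_a$ by disjoint circles in $\partial U$. For $a>m$, the circle bounds a disc in $V-\operatorname{Int}U$. For $a\le m$, it is homotopic in $V-\operatorname{Int}U$ to the boundary of the cocore of $h_a$.

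By general position, the circles therefore bound disjoint embedded 2-discs $d_1,\dots,d_r$ in $Z-\operatorname{Int}U$. For $i\le m$, the disc $d_i$ meets $D_i$ transversely in one point. There are no other intersections between the $d_a$ and the $D_i$.

Thicken the $d_a$ to 2-handles, and let $Z_0$ be their union with $U$. We may assume that $Z_0\cap D_i$ is the cocore of the $i$-th handle. By the choice of the $\rho_a$, both $Z_0$ and $\partial Z_0$ are simply connected, and $Z_0\to Z$ is a homology equivalence.

By van Kampen's theorem, excision and duality, $W=Z-\operatorname{Int}Z_0$ is a simply connected $h$-cobordism. Its dimension is at least six. So $W\cong S^{n+2}\times[0,1]$ relative to $\partial Z$ [M2].

The belt spheres of the 2-handles form an $r$-component $n$-link in $\partial Z_0\cong S^{n+2}$. Its complement is diffeomorphic to the complement of the $r$ circles in $\partial U$. Hence its group is $F_r$. The cylinders $D_i\cap W$ form a concordance from $L$ to the first $m$ components of this link. ∎

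Now let $L$ be arbitrary. For knots $J=(J_1,\dots,J_m)$, let $L\#J$ be obtained by tying $J_i$ into $K_i$ inside a small ball. This operation has three standard properties.

- It preserves concordance: tie $J_i$ along an arc running from one end of the $i$-th cylinder to the other.
- If each $J_i$ is slice, then $L\#J$ is concordant to $L$.
- The group of $L\#J$ maps onto the group of $L$, by abelianizing the groups of the $J_i$.

Let $J_i$ have the knot type of $K_i$, and let $-J_i$ be its reversed mirror image. The components of $L\#(-J)$ have slice discs. By Lemma 6, this link is concordant to a sublink $L'$ of a homology boundary link $L''$.

By the first two properties, $L$ is concordant to $L\#(-J)\#J$, and hence to $L'\#J$. By the third, tying the $J_i$ into the corresponding components of $L''$ gives a homology boundary link. It contains $L'\#J$. This proves Theorem 4.2. ∎

## 8. Further results

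Starting from disjoint discs, we can prescribe which pairs meet. The case of two vertices and one edge in the next theorem is [Og, Theorem 4.1].

**Theorem 8.1.** *Let $L$ be an $m$-component $n$-link with $n\ge2$ even, and let $\Theta$ be a simple graph with vertices $1,\dots,m$. There are slice discs $D_i$ for the $K_i$, transverse and without triple points, such that:*

1. *if $ij$ is an edge of $\Theta$, then $D_i\cap D_j$ is a trivial $(n-1)$-knot in both discs;*
2. *all other pairs of discs are disjoint.*

**Proof.** Take the discs of Theorem 4.1. In the unit sphere of $\mathbb C^2\times\mathbb R^n$, the $(n+1)$-spheres $\{z_1=0\}$ and $\{z_2=0\}$ meet transversely in a standard $S^{n-1}$. For each edge $ij$, place a copy of this pair in its own small ball away from the discs. Tube one sphere to $D_i$ and the other to $D_j$, along disjoint arcs in general position. ∎

Theorem 4.3 also applies to some classical links.

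**Theorem 8.2.** *Let $\pi$ be the group of an $n$-link with $n\ge2$, or of a 1-link all of whose Milnor invariants vanish. Then $\pi/\gamma_\omega\pi$ is finitely presented, and $[\pi,\gamma_\omega\pi]=\gamma_\omega\pi$.*

**Proof.** The group $P=\pi/\gamma_\omega\pi$ is finitely generated and parafree, by §3 for $n\ge2$ and by [M1] for $n=1$. By Theorem 4.3, it is finitely presented and $H_2(P)=0$. In the exact sequence
$$H_2(P)\to\gamma_\omega\pi/[\pi,\gamma_\omega\pi]\to H_1(\pi)\to H_1(P),$$
the last map is an isomorphism. So the second term vanishes. ∎

**Note.** We do not decide whether the words "a sublink of" can be removed from Theorem 4.2, and we do not classify odd dimensional links up to concordance.

## References

[Bar] A. Bartels, Higher dimensional links are singular slice, *Math. Ann.* 320 (2001).

[BT] A. Bartels and P. Teichner, All two dimensional links are null homotopic, *Geom. Topol.* 3 (1999).

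[Bau] G. Baumslag, Groups with the same lower central sequence as a relatively free group I, *Trans. Amer. Math. Soc.* 129 (1967).

[BR] M. Bridson and A. Reid, Nilpotent completions of groups, Grothendieck pairs, and four problems of Baumslag, *Int. Math. Res. Not.* (2015).

[Br] K. Brown, *Cohomology of groups*, Springer, 1982.

[CS] S. Cappell and J. Shaneson, Link cobordism, *Comment. Math. Helv.* 55 (1980).

[C1] T. Cochran, Slice links in $S^4$, *Trans. Amer. Math. Soc.* 285 (1984).

[C2] T. Cochran, Link concordance invariants and homotopy theory, *Invent. Math.* 90 (1987).

[CO] T. Cochran and K. Orr, Not all links are concordant to boundary links, *Ann. of Math.* 138 (1993).

[FH] M. Feighn and M. Handel, Mapping tori of free group automorphisms are coherent, *Ann. of Math.* 149 (1999).

[FK] S. Fisher and K. Klinge, Dimension drop in residual chains, preprint.

[FLS] S. Fisher, M. Linton and P. Sánchez-Peralta, Coherent RFRS groups, arXiv:2603.16763.

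[Ha] A. Haefliger, Plongements différentiables de variétés dans variétés, *Comment. Math. Helv.* 36 (1961).

[Ke] M. Kervaire, Les nœuds de dimensions supérieures, *Bull. Soc. Math. France* 93 (1965).

[KM] M. Kervaire and J. Milnor, Groups of homotopy spheres I, *Ann. of Math.* 77 (1963).

[Ki] D. Kielak, Residually finite rationally solvable groups and virtual fibring, *J. Amer. Math. Soc.* 33 (2020).

[Ko] D. Kochloukova, The free multiplicative Lie algebra $L(P)$ for a finitely generated parafree group $P$, arXiv:2609.19595.

[Le] J. Levine, Link concordance and algebraic closure II, *Invent. Math.* 96 (1989).

[Lü] W. Lück, *$L^2$-invariants: theory and applications to geometry and $K$-theory*, Springer, 2002.

[LO] W. Lück and D. Osin, Approximating the first $L^2$-Betti number of residually finite groups, *J. Topol. Anal.* 3 (2011).

[MS] M. Miller and R. Stees, Non-concordant 2-links in simply-connected 4-manifolds, arXiv:2610.38979.

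[M1] J. Milnor, Isotopy of links, in *Algebraic geometry and topology*, Princeton, 1957.

[M2] J. Milnor, *Lectures on the $h$-cobordism theorem*, Princeton, 1965.

[Og] E. Ogasa, Link cobordism and the intersection of slice discs, *Bull. London Math. Soc.* 31 (1999); arXiv:1803.02892.

[OS] B. Okun and K. Schreve, Orders and fibering, arXiv:2403.16102.

[RZ] L. Ribes and P. Zalesskii, *Profinite groups*, 2nd ed., Springer, 2010.

[St] J. Stallings, Homology and central series of groups, *J. Algebra* 2 (1965).

[Wa] C. T. C. Wall, *Surgery on compact manifolds*, 2nd ed., Amer. Math. Soc., 1999.
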